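# Continuously varying logarithmic corrections for the 4-dimensional λ-self-avoiding walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** The λ-SAW of Kozdron and Lawler weights a self-avoiding path by the exponential of λ times the mass of the random walk loops that it meets. It is the self-avoiding walk for λ = 0 and carries the loop-erased weight for λ = 1. We determine its behaviour on $\mathbb Z^4$ for every λ ≥ 0, for sufficiently spread-out steps. The partition function and the mean-square displacement both have a logarithmic correction with exponent $(1+\sqrt{1+3\lambda})/(7+\sqrt{1+3\lambda})$, and the rescaled path converges to Brownian motion. We also prove a law of large numbers for the capacity of the path. The proof is a renormalisation group analysis in the memory of the walk, with two marginal coupling constants.

## 1 Introduction and main results

### 1.1 Introduction

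The two basic models of a random simple path are the self-avoiding walk (SAW) and the loop-erased random walk (LERW). Kozdron and Lawler [12] placed them in a one-parameter family, the λ-SAW, in which the path interacts with the random walk loop measure. In dimension $d=2$, the scaling limit is conjectured to be the Schramm–Loewner evolution with central charge $-2\lambda$, so the critical exponents should vary continuously with λ. In dimensions $d\ge5$, both SAW [9] and LERW [13] are diffusive. Helmuth [10] proved diffusive behaviour in high dimensions for a related interpolation, the loop-weighted walk.

In the critical dimension $d=4$, the two models are distinguished by powers of a logarithm. For LERW, the mean-square displacement has exponent $\frac13$ on the logarithm. The Brownian limit and this exponent are due to Lawler [13, 14], with sharp asymptotics by Lawler, Sun and Wu [16]. For SAW, the predicted exponent is $\frac14$ (see [8]). For the continuous-time weakly self-avoiding walk, the corresponding corrections are known for the susceptibility [2] and the correlation lengths of finite order [3]. The end-to-end distance is known on a hierarchical lattice [4].

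The first group of results rests on loop erasure and the second on a supersymmetric integral representation. Each tool is tied to a single value of λ. In this paper we find the exponent for all $\lambda\ge0$.

### 1.2 The model

Let $\Omega=\{x\in\mathbb Z^4:0<\|x\|_\infty\le L\}$. By *random walk* we mean the walk whose steps are uniform on $\Omega$. Let $\sigma^2\sim L^2/3$ be the variance of one coordinate of a step, and let $G$ be the Green function. For a finite set $A$ and $y\in A$, let $e_A(y)$ be the probability that the walk from $y$ never returns to $A$. The *capacity* is $\operatorname{Cap}A=\sum_{y\in A}e_A(y)$.

The *loop measure* $\mathfrak m$ gives mass $k^{-1}|\Omega|^{-k}$ to each rooted loop of $k\ge1$ steps. We write $\mathfrak m(A_1,\dots,A_j)$ for the mass of the loops that meet every $A_i$, and use the same notation for other measures. For $\lambda\ge0$, let

$$c_n=\sum_\omega e^{\lambda\mathfrak m(\omega)},\qquad \mathbb P_n(\omega)=c_n^{-1}e^{\lambda\mathfrak m(\omega)},$$

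where $\omega=(\omega_0,\dots,\omega_n)$ ranges over the self-avoiding paths from $0$ with steps in $\Omega$. The case $\lambda=1$ corresponds to LERW, because $|\Omega|^{-n}e^{\mathfrak m(\omega)}$ is the total weight of the walks whose loop erasure is $\omega$ [15, Proposition 9.5.1].

### 1.3 Main results

Let

$$\theta=\theta(\lambda)=\frac{1+\sqrt{1+3\lambda}}{7+\sqrt{1+3\lambda}}.\tag{1.1}$$

**Theorem 1.1.** *Let $\lambda\ge0$, and let $L$ be sufficiently large, depending on λ. There are constants $\mu,\mathsf A,\mathsf D>0$ such that the following hold as $n\to\infty$.*

*(i) $c_n\sim\mathsf A\mu^n(\log n)^\theta$.*

*(ii) $\mathbb E_n|\omega_n|^2\sim4\mathsf D\,n(\log n)^\theta$.*

*(iii) Under $\mathbb P_n$, the linearly interpolated path $(\mathsf Dn(\log n)^\theta)^{-1/2}\,\omega_{nt}$, $0\le t\le1$, converges in law to standard Brownian motion in the uniform topology.*

**Theorem 1.2.** *Under the same hypotheses,*

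$$\mathbb E_n\left|\frac{\log n}{\mathbb E_n|\omega_n|^2}\operatorname{Cap}\omega-\frac{\pi^2\sigma^2}{2}(1-\theta)\right|\to0 .$$

The exponent increases strictly from $\theta(0)=\frac14$, through $\theta(1)=\frac13$, to the limit $1$. Thus distinct values of λ give distinct asymptotic behaviour. To our knowledge, no logarithmic exponent was previously known for $\lambda\notin\{0,1\}$. For the range of simple random walk, the analogue of Theorem 1.2 holds with $\theta=0$ [1, 6]. A law of large numbers for the capacity of LERW is proved in [17].

The theorems do not cover the nearest-neighbour model. They also do not cover negative λ, where the loops act attractively, although (1.1) remains real for $\lambda\ge-\frac13$.

The proof follows two coupling constants as the memory $n$ of the interaction is doubled. The constant $v$ measures the repulsion between two pieces of the path, and $w$ measures the chance that a random walk hits a piece. To leading order, with $D$ the diffusion constant,

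$$\frac{dv}{d\log n}=-4v^2+\lambda w^2,\qquad\frac{dw}{d\log n}=-2w^2-vw,\qquad\frac{d\log D}{d\log n}=v.\tag{1.2}$$

The square root in (1.1) comes from the stable fixed point of $v/w$.

Several ingredients have antecedents. Induction on the memory was used for $d\ge5$ by Brydges and Spencer [5]. The use of an excluded volume as the running coupling constant is the idea of direct renormalisation in polymer physics [7, 8]. The first two equations in (1.2) agree formally with the one-loop equations of the $O(n_1)\times O(n_2)$ model [11], with $n_1=0$, $n_2=-2\lambda$ and no self-interaction of the second field. We obtain powers of logarithms by multiplying one-step factors along a marginal flow, as in [2, 18].

## 2 Reformulation of the problem

We first write the weight as a repulsive interaction between pairs of times. We then introduce the set functions that measure this interaction on large scales.

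### 2.1 The pair potential

Let $\mathfrak n$ be $\lambda\mathfrak m$ together with an infinite mass on each one-point loop. For any path $\omega$ and $i<j$, let $\Phi_{ij}\in[0,\infty]$ be the $\mathfrak n$-mass of the loops that contain $\omega_i$ and $\omega_j$ but none of $\omega_{i+1},\dots,\omega_{j-1}$. A loop that meets $\omega$ at $k\ge1$ times contributes to $k-1$ pairs. Therefore

$$\mathbb 1_{\{\omega\text{ self-avoiding}\}}\,e^{\lambda\mathfrak m(\omega)}=e^{\lambda(n+1)\mathfrak m(\{0\})}\exp\Big(-\sum_{0\le i<j\le n}\Phi_{ij}\Big).\tag{2.1}$$

### 2.2 Links and excluded volume

The *soup* consists of a Poisson process of loops of intensity $\lambda\mathfrak m$ and all the one-point loops. We denote its law by $\mathbf P$. Two sets are *linked* if a loop of the soup meets both. This has probability $U(A,B)=1-e^{-\mathfrak n(A,B)}$. They are *ρ-linked* if a loop contains points $y\in A$, $z\in B$ with $|y-z|\le\rho$. We call this probability $U_\rho(A,B)$, and define the *excluded volume*

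$$\mathcal A_\rho(A,B)=\sum_xU_\rho(A+x,B).$$

Similarly, let $\mathcal T_\rho(A,A',B)$ be the sum over $x,x'$ of the probability that a single loop contains points $y\in A+x$, $y'\in A'+x'$, $z\in B$ with $|y-z|,|y'-z|\le2\rho$. Like the capacity, $\mathcal A_\rho$ and $\mathcal T_\rho$ are increasing, subadditive and translation invariant in each set.

If $\mathcal S$ is a set of loops, let $[\mathcal S]$ be the event that the soup contains one of them. Then

$$0\le\mathbf P\Big(\bigcap_i[\mathcal S_i]\Big)-\prod_i\mathbf P[\mathcal S_i]\le\sum_{i<j}\mathbf P[\mathcal S_i\cap\mathcal S_j].\tag{2.2}$$

The lower bound is the Harris inequality. The upper bound holds because disjoint sets of loops are independent.

### 2.3 Random walk estimates

Let $\nu_0$ be the intensity measure of random interlacements [19, 20]. It is a translation invariant measure on doubly infinite trajectories with the following property. For finite $A$, the trajectories that first meet $A$ at $y$ have mass $e_A(y)$, and continue from $y$ as random walks. In particular, $\nu_0(A)=\operatorname{Cap}A$.

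The next lemma is proved in Appendix A. Its constants do not depend on $L$.

**Lemma 2.1.** *Let $L$ be large and $r\ge L$. Let $A,A',B$ lie in the ball of radius $r$ about $0$. There is a constant $C_0$ such that the following hold.*

*(i) $G(x)\le\mathbb 1_{x=0}+CL^{-2}(L+|x|)^{-2}$, and $G(x)=(2\pi^2\sigma^2|x|^2)^{-1}(1+O(L/|x|))$ for $|x|\ge L$.*

*(ii) For distinct points, $U(y,z)\le CG(y-z)^2$ and $\mathfrak m(y,y',z)\le CL^{-12}$.*

*(iii) For $|x|\ge C_0r$, up to factors $1+O((r/|x|)^{1/2})$,*

$$U(A+x,B)=\lambda\operatorname{Cap}A\operatorname{Cap}B\;G(x)^2,\qquad\nu_0(A+x,B)=2\operatorname{Cap}A\operatorname{Cap}B\;G(x).$$

*(iv) If $0,x,x'$ are at mutual distances at least $C_0r$, then $\mathfrak m(A+x,A'+x',B)\le C(L^{-2}r^{-2}\max\operatorname{Cap})^3$, with the maximum over the three sets.*

*(v) For $\rho\ge r$,*

$$\sum_{|x|\le\rho}\nu_0(A+x,B)\le CL^{-2}\rho^2\operatorname{Cap}A\operatorname{Cap}B,$$

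$$\sum_{|x|,|x'|\le\rho}\nu_0(A+x,A'+x',B)\le CL^{-4}\rho^4\operatorname{Cap}A\operatorname{Cap}A'\operatorname{Cap}B.$$

By (i) and (ii), for all finite sets and $\rho\ge2$,

$$\operatorname{Cap}A\le|A|,\qquad\mathcal A_\rho(A,B)\le|A||B|(1+CL^{-4}\log\rho).\tag{2.3}$$

For sets as in the lemma, $U_\rho(A+x,B)$ equals $U(A+x,B)$ when $|x|\le\rho-2r$ and vanishes when $|x|>\rho+2r$. Hence (iii) gives, for $2C_0r\le\rho\le\rho'$,

$$\mathcal A_{\rho'}(A,B)-\mathcal A_\rho(A,B)=\frac{\lambda\operatorname{Cap}A\operatorname{Cap}B}{2\pi^2\sigma^4}\Big(\log\frac{\rho'}\rho+O\big((r/\rho)^{1/2}\big)\Big).\tag{2.4}$$

## 3 Renormalisation group flow

In Sections 3.1–3.2 we define the finite-memory models, the induction hypothesis and the coupling constants. The single step is stated in Section 3.3, with its proof deferred to Sections 4–5. It is iterated in Section 3.4.

### 3.1 Parameters and finite memory

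We fix a small $\delta>0$, then a much smaller $\eta>0$, and set $p=\lceil\eta^{-2}\rceil$ and $q=p^2$. We choose $L$ last. For a power of two $l$, let

$$\varepsilon_l=(L^4+\log l)^{-1},$$

and let $N_l$ and $K_l$ be the least powers of two above $\varepsilon_l^{-\delta}$ and $\varepsilon_l^{-\eta}$. Let $n_0=N_1^2$. Let $\mathcal I_l$ be the set of pairs $(i,j)$ with $0<j-i\le l$ if $l>n_0$, and the empty set if $l\le n_0$.

A *word* $\alpha$ is a finite sequence of steps, identified with a path from $0$. Its weight at *level* $l$ is

$$W_l(\alpha)=(z_l/|\Omega|)^{|\alpha|}\exp\Big(-\sum_{(i,j)\in\mathcal I_l}\Phi_{ij}(\alpha)\Big).$$

Here $z_l=1$ for $l\le n_0$, and later values of $z_l$ will be constructed. Since $\Phi\ge0$, concatenation obeys $W_l(\alpha\beta)\le W_l(\alpha)W_l(\beta)$. Let $Z_{l,t}$ be the total weight of the words of length $t$, and let $P_{l,t}$ be the normalised measure.

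For a time interval $J=[i,j]$, let $\omega(J)$ be the set of sites visited, let $X_J=\omega_j-\omega_i$, and let $r_J=\max_{k\in J}|\omega_k-\omega_i|$ be the *radius*. We write $\phi_R(x)=(2\pi R^2)^{-2}e^{-|x|^2/2R^2}$.

### 3.2 Induction hypothesis and coupling constants

The hypothesis $\mathrm{IH}_l$ has four parts.

**(H1)** There are functions $h,h^*\ge0$ of a word, depending only on its last and its first $l$ steps respectively, with $h(\varnothing)h^*(\varnothing)>0$, such that for all $\alpha,\beta$ and all $t\ge K_ll$,

$$\Big|\sum_{|\gamma|=t}W_l(\alpha\gamma\beta)-W_l(\alpha)h(\alpha)h^*(\beta)W_l(\beta)\Big|\le e^{-t/l}\,W_l(\alpha)W_l(\beta).\tag{3.1}$$

Also, $Z_{l,t}\le\varepsilon_l^{-2}$ for $t\ge l$, and $|\log(z_l/z_{l/2})|\le\varepsilon_l^{1/2}/l$.

By (3.1), $Z_{l,t}$ has a limit $Z_l>0$. Far from its ends, $P_{l,t}$ converges to a stationary measure $P_l$, which gives mass $h^*(\alpha)W_l(\alpha)h(\alpha)$ to a word of length at least $l$. This measure is exponentially mixing, so $D_l=\lim_{t\to\infty}E_l|\omega_t|^2/4t$ exists. In the remaining parts, $R=(D_ll)^{1/2}$ and $\rho_l=N_l^2R$.

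**(H2)** For words of length $l$,

$$\|r\|_{L^q(W_l)}\le K_lR,\qquad\|\operatorname{Cap}\|_{L^p(W_l)}\le K_l\varepsilon_lL^2R^2,$$

$$\|\mathcal A_{\rho_l}\|_{L^p(W_l\otimes W_l)}\le K_l\varepsilon_lR^4,\qquad E_l^{\otimes3}\,\mathcal T_{\rho_l}\le K_l\varepsilon_l^2R^8.$$

**(H3)** Under $P_l$, the conditional law of $X_{[0,l]}$ given all steps outside $[0,l]$ has expected $\ell^1$ distance at most $\frac1{100}$ from $\phi_R$.

**(H4)** For every $T$ and every interval $J\subset[0,T]$ of length at most $N_ll$,

$$E_{l,T}\Big[1-\exp\Big(-\sum_{i<j\text{ in }J,\ (i,j)\notin\mathcal I_l}\Phi_{ij}\Big)\Big]\le\varepsilon_l^{3/4}.$$

To define the coupling constants, let $\omega,\omega'$ be independent with law $P_l$. Write $f(t)=E\operatorname{Cap}\omega[0,t]$ and $f(t,t')=E\mathcal A_\rho(\omega[0,t],\omega'[0,t'])$, and set

$$\kappa_l(t)=\frac{f(2t)-f(t)}t,\qquad g_l^\rho(t,t')=\frac{f(2t,2t')-f(2t,t')-f(t,2t')+f(t,t')}{tt'}.$$

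Let $\kappa_l=\kappa_l(l)$, and

$$g_l=\lim_{\rho\to\infty}\Big(g_l^\rho(l,l)-\frac{\lambda\kappa_l^2}{2\pi^2\sigma^4}\log\frac\rho{\sigma\sqrt l}\Big),\qquad v_l=\frac{g_l}{(2\pi D_l)^2},\qquad w_l=\frac{\kappa_l}{4\pi^2\sigma^2D_l}.\tag{3.2}$$

The limit exists by (2.4).

### 3.3 A single renormalisation group step

**Theorem 3.1.** *There is $\epsilon_*>0$ such that the following holds for large $L$. Let $n\ge n_0$ be a power of two. Suppose that every power of two $l\in[N_1/2,n]$ satisfies $\mathrm{IH}_l$ and*

$$|v_l|,\,w_l\le K_l^{1/2}\varepsilon_l,\qquad Z_l\le\varepsilon_l^{-1},\qquad\tfrac12\le D_l/\sigma^2\le\varepsilon_l^{-1}.\tag{3.3}$$

*Then $\mathrm{IH}_{2n}$ holds for some $z_{2n}$. With $\varepsilon=\varepsilon_n$, the ratios $Z_{2n}/Z_n$ and $D_{2n}/D_n$ are $1+O(\varepsilon^{\epsilon_*})$, and $v$ and $w$ change by $O(\varepsilon^{1+\epsilon_*})$. If $n>n_0$, then more precisely*

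$$\log\frac{Z_{2n}}{Z_n}=v_n\log2+O(\varepsilon^{1+\epsilon_*}),\qquad\log\frac{D_{2n}}{D_n}=v_n\log2+O(\varepsilon^{1+\epsilon_*}),\tag{3.4}$$

$$\begin{aligned}v_{2n}-v_n&=(-4v_n^2+\lambda w_n^2)\log2+O(\varepsilon^{2+\epsilon_*}),\\w_{2n}-w_n&=(-2w_n^2-v_nw_n)\log2+O(\varepsilon^{2+\epsilon_*}).\end{aligned}\tag{3.5}$$

*The implied constants are independent of $L$ and $n$.*

### 3.4 The complete flow

**Lemma 3.2.** *For $N_1/2\le l\le n_0$, $\mathrm{IH}_l$ holds with $Z_l=1$ and $D_l=\sigma^2$. Moreover, $v_l$ and $w_l$ equal $(1+o(1))(4\pi^2\sigma^4)^{-1}$ as $L\to\infty$.*

*Proof.* These levels are the random walk, and $l$ and $N_l$ are at most small powers of $L$. We take $h=h^*=1$ in (H1). The radius bound in (H2) is standard. By (2.3) and Lemma 2.1(ii),

$$\operatorname{Cap}\le l+1,\qquad\mathcal A_{\rho_l}\le2(l+1)^2,\qquad\mathcal T_{\rho_l}\le(l+1)^3(2+CL^{-12}\rho_l^8)\le3(l+1)^3.$$

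Since $\varepsilon_l\asymp L^{-4}$ and $R^2\asymp L^2l$, this gives the rest of (H2). Part (H3) follows from (A.1). The expectation in (H4) is at most $\sum_{i<j}EU(\omega_i,\omega_j)\le C(N_ll)^2L^{-4}$.

For two independent walks of length $2l$, the differences $\omega_i-\omega'_j$ are all distinct with probability $1-O(l^4L^{-4})$. Also $\mathcal A_\rho(A,B)\ge|A-B|$ and $e_A(y)\ge1-C|A|L^{-4}$. With (2.3)–(2.4), this gives $\kappa_l=1+o(1)$ and $g_l=1+o(1)$. ∎

**Proposition 3.3.** *For large $L$, $\mathrm{IH}_n$ and (3.3) hold at every level $n\ge N_1/2$. As $n\to\infty$ through powers of two, there are $\mathsf Z,\mathsf D>0$ with*

$$Z_n\sim\mathsf Z(\log n)^\theta,\qquad D_n\sim\mathsf D(\log n)^\theta,\qquad w_n\sim\frac{1-\theta}{2\log n}.$$

*Proof.* Let $u_n=v_n/w_n$, and let $u_\pm=\frac13(1\pm\sqrt{1+3\lambda})$ be the roots of $\lambda+2u-3u^2$. Then $u_-\le0$, $u_+\ge\frac23$, and $\theta=u_+/(2+u_+)$. We add to the induction the bounds

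$$\tfrac12\le u_n\le u_++1,\qquad\varepsilon_n^{-1}\le w_n^{-1}\le(u_++6)\varepsilon_n^{-1}.\tag{3.6}$$

By Lemma 3.2 and the first part of Theorem 3.1, all the hypotheses hold up to level $2n_0$.

Suppose they hold up to level $n\ge2n_0$. By (3.5),

$$w_{2n}^{-1}=w_n^{-1}+(2+u_n)\log2+O(\varepsilon_n^{\epsilon_*}),$$

$$u_{2n}-u_+=(u_n-u_+)\big(1-3w_n(u_n-u_-)\log2\big)+O(\varepsilon_n^{1+\epsilon_*}).$$

The factor multiplying $u_n-u_+$ lies in $[0,1-c\varepsilon_n]$, and $\varepsilon_{2n}^{-1}=\varepsilon_n^{-1}+\log2$. Hence (3.6) holds at level $2n$.

Set $y_n=(\varepsilon_n/\varepsilon_1)^{c'}$, with $c'=\frac12\min\{c,\epsilon_*,1\}$. Iteration of the second equation gives $|u_l-u_+|\le Cy_l$ for all levels $l\le2n$. The first equation then gives

$$w_l=\frac{\varepsilon_l}{2+u_+}(1+O(y_l)),\qquad v_l=\theta\varepsilon_l(1+O(y_l)).$$

By (3.4), the increments of $\log(Z_l\varepsilon_l^\theta)$ and $\log(D_l\varepsilon_l^\theta)$ are $O(\varepsilon_ly_l)$. These are summable over powers of two, uniformly in $L$. Thus $Z_{2n}$ and $D_{2n}/\sigma^2$ are at most $C(\varepsilon_1/\varepsilon_{2n})^\theta\le\varepsilon_{2n}^{-1}$. Also $D_l$ increases after level $2n_0$, since $v_l\ge c\varepsilon_l$. This proves (3.3) at level $2n$ and completes the induction. The same estimates give the asymptotic formulas. ∎

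## 4 Non-perturbative estimates

Throughout Sections 4–5 we assume the hypotheses of Theorem 3.1. We compare levels $n$ and $2n$ with a much lower level $m$. At that level, a path of length $n$ consists of many nearly independent pieces. Sections 4.1–4.4 study level $m$, and Section 4.5 proves $\mathrm{IH}_{2n}$.

### 4.1 Conventions and mixing

Write $\varepsilon,K,N$ for $\varepsilon_n,K_n,N_n$, and set

$$m=n/N,\quad s=mN^{3/4},\quad D=D_m,\quad R_t=(Dt)^{1/2},\quad\rho=N^3R_m,\quad\varphi_t=\phi_{R_t}.$$

The parameters $\varepsilon_l,K_l,N_l$ vary by at most a factor two for $m\le l\le2n$. Lengths such as $mN^{3/4}$ are rounded to powers of two. Unless stated otherwise, $P$ denotes $P_m$ or any $P_{m,T}$, and intervals have lengths in $[m,N^3m]$.

Multiplicative constants may depend on $\lambda,\delta,\eta$. The *exponents* in $\varepsilon^{-C}$, $N^C$, $K^C$ and $N^{-c}$ are absolute positive numbers. We can therefore choose δ and then η so that, in each of the finitely many instances below,

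$$N^C\le\varepsilon^{-1/100},\qquad K^C\le N^{c/2},\qquad\varepsilon^{-C/p}\le K^{1/10}.$$

We write $x\lesssim y$ for $x\le K^Cy$. A quantity is *negligible* if it is $O(\varepsilon^k)$ for every $k$. An event is *rare* if its probability is at most $\varepsilon^{1/(2\eta)}$. By Markov's inequality, $\|Y\|_p\lesssim y$ implies $|Y|\lesssim y$ outside a rare event, simultaneously for $N^C$ such variables.

Each observable that we estimate is bounded by $\varepsilon^{-C}$ times the required accuracy. The bound is either deterministic, by (2.3), or in $L^2$, by the moments of the radius. We therefore discard rare events and negligible errors in total variation without further comment.

For all $t$,

$$1\le Z_{m,t}\le C\varepsilon^{-2}.\tag{4.1}$$

The lower bound follows from $Z_{m,t}^k\ge Z_{m,kt}\to Z_m>0$. For the upper bound when $t<m$, choose a power of two $l\in(t/2,t]$, and use $Z_{m,t}\le(z_m/z_l)^tZ_{l,t}$ and (H1). Submultiplicativity, (4.1) and (3.1) now give two properties of $P$.

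**(M1)** The law of the steps in one interval is at most $\varepsilon^{-C}W_m$. For two non-overlapping intervals it is at most $\varepsilon^{-C}W_m\otimes W_m$.

**(M2)** Up to a negligible error in total variation, the steps in intervals at mutual distances at least $Km$ are independent. With the same error, the law in an interval does not depend on the position of an end of the path that is at least $Km$ away.

These properties also hold at any other level at which (H1) is known. In addition, $P$ is invariant under lattice symmetries. Given $m$ consecutive steps, the steps on their two sides are independent.

### 4.2 The displacement

**Lemma 4.1.** *Let $J$ have length $t$.*

*(i) $E|X_J|^2=4R_t^2+O(K^CR_m^2)$.*

*(ii) $\|r_J\|_q\lesssim R_t$. If $t\ge mN^{1/2}$, then $\|r_J\|_q\le CR_t$.*

*(iii) If $t\ge\frac12mN^{1/4}$ and $|\xi|\le K/R_t$, then $Ee^{i\xi\cdot X_J}=e^{-R_t^2|\xi|^2/2}+O(N^{-c})$.*

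*Proof.* (i) Cut $J$ into pieces of length $m$ and a remainder. By (M1) and (H2), each radius has $L^q$ norm $\lesssim R_m$. The displacements are centred. By (3.1), the covariance of two pieces at distance $km\ge Km$ is at most $\varepsilon^{-C}e^{-k}R_m^2$. By (M2), closer pairs have their stationary covariance up to a negligible error, apart from $O(K^2)$ pairs near the ends. The stationary covariances of one piece with all pieces sum to $4Dm$. This proves (i).

(ii) We may take $t=km$. Let $r_{(1)}\ge r_{(2)}$ be the two largest radii of the pieces, and let $M=R_m/\varepsilon$. Since $r_J\le r_{(1)}+kr_{(2)}$,

$$r_J\mathbb 1_{r_J>2M}\le2r_{(1)}+2k^2r_{(2)}^2/M.$$

Summation over pieces and pairs of pieces, with (M1), gives $\|r_{(1)}\|_q\lesssim R_m$ and $\|r_{(2)}^2\|_q\lesssim R_m^2$. As $k^2\varepsilon\le1$, the right-hand side has $L^q$ norm $\lesssim R_m$.

It remains to estimate the bounded variable $r_J\wedge2M$, for which (M2) may be used. Sort the pieces by their index modulo $K+1$, so that each class is independent. The radius $r_J$ is at most $r_{(1)}$ plus the sum over classes of the largest partial sum of displacements. For independent centred $X_i$, the Doob and Rosenthal inequalities bound the $L^q$ norm of the largest partial sum by

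$$C\Big(\sum\|X_i\|_2^2\Big)^{1/2}+C\Big(\sum\|X_i\|_q^q\Big)^{1/q}.$$

This proves the first bound. For the second, repeat the argument with pieces of length $s_1=mN^{1/4}$ and two classes. Now $\|X_i\|_2\le3R_{s_1}$ by (i), so the result is $CR_t+K^CR_{s_1}$.

(iii) Cut $J$ into pieces of length about $(tm)^{1/2}$, separated by gaps of length $Km$. By the covariance bounds, the gaps contribute at most $N^{-c}R_t$ to $X_J$ in $L^2$. The pieces are independent by (M2), and their covariance matrices are scalar by symmetry. Expand their characteristic functions to second order, using (i) for the variance and (ii) for the remainder. ∎

### 4.3 A conditional local limit theorem

**Lemma 4.2.** *Let $J$ have length $t\ge mN^{1/4}$, and let $\mathcal O$ be generated by the steps outside $J$. There is an $\mathcal O$-measurable function ψ with $0\le\psi(x)\le P(X_J=x\mid\mathcal O)$, such that $1-E\sum_x\psi(x)$ is negligible and*

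$$\sup\psi\lesssim R_t^{-4},\qquad E\sup|\psi-\varphi_t|\le N^{-c}R_t^{-4}.$$

*Proof.* Choose $k\asymp t/(Km)$ pieces of length $m$ in $J$, at distance at least $4Km$ from each other and from the ends of $J$. Given all the other steps, their displacements are independent. Each conditional law depends only on the $m$ steps on either side of the piece. Call a piece *good* if this law is within $\frac1{10}$ of $\varphi_m$ in $\ell^1$. By (H3) and (M2), up to a negligible error, pieces are good independently and with probability at least $\frac9{10}$.

For a good piece, let χ be the minimum of its law and $\varphi_m$, normalised to have mass one. The law dominates $\frac12\chi$, and $\chi\le2\varphi_m$. For $|z|\le cR_m$, the minimum of χ and $\chi(\cdot+z)$ has mass at least $\frac12$ in a ball of radius $CR_m$. By the Cauchy–Schwarz inequality, $\sum_x\chi(x)\chi(x+z)\ge cR_m^{-4}$ for these $z$. Since

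$$1-|\hat\chi(\xi)|^2=\sum_{x,z}\chi(x)\chi(x+z)(1-\cos\xi\cdot z),$$

we obtain, on $[-\pi,\pi]^4$,

$$|\hat\chi(\xi)|\le e^{-c\min\{1,R_m^2|\xi|^2\}},\qquad\int|\hat\chi|^2\le CR_m^{-4}.$$

Sample each good piece by tossing a fair coin and drawing from χ on heads. Let $\mathcal E$ be the event that at least $k/4$ pieces are drawn in this way. Its complement has negligible probability. Define $\psi(x)=P(X_J=x,\ \mathcal E\mid\mathcal O)$.

Since $kR_m^2\asymp R_t^2/K$, the bounds on $\hat\chi$ show that the integral of $|\hat\psi|$ over $|\xi|\ge K/R_t$ is a negligible multiple of $R_t^{-4}$. This gives the bound on $\sup\psi$. For $|\xi|\le K/R_t$, remove $Km$ steps from each end of $J$, and apply (M2) and Lemma 4.1. We find that $E|\hat\psi(\xi)-e^{-R_t^2|\xi|^2/2}|\le N^{-c}$. Fourier inversion completes the proof. ∎

We use three consequences. First,

$$E\big\|P(X_J=\cdot\mid\mathcal O)-\varphi_t\big\|_1\le N^{-c}.\tag{4.2}$$

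Next, if $F(x)\ge0$ is $\mathcal O$-measurable, then with the conventions of Section 4.1,

$$EF(X_J)\lesssim R_t^{-4}\,E\sum_xF(x).\tag{4.3}$$

Finally, if $\sum_xF(x)\lesssim M$ outside a rare event, then

$$EF(X_J)=E\sum_x\varphi_t(x)F(x)+O(N^{-c}MR_t^{-4}).\tag{4.4}$$

### 4.4 Capacity and excluded volume

**Lemma 4.3.** *For pieces of lengths $t,t',t''$ of independent paths,*

$$\|\operatorname{Cap}\|_p\lesssim\varepsilon L^2R_t^2,\qquad\|\mathcal A_\rho\|_p\lesssim\varepsilon R_t^2R_{t'}^2,\qquad E_m^{\otimes3}\,\mathcal T_\rho\lesssim\varepsilon^2R_m^2R_t^2R_{t'}^2R_{t''}^2.$$

*Proof.* By subadditivity we may take all lengths equal to $m$. With $\rho_m$ in place of ρ, the bounds follow from (H2) and (M1). It remains to raise the cutoff.

A radius exceeds $r=K^2R_m$ with probability at most $\varepsilon^{-C}K^{-q}$. Since $q=p^2$, this event can be discarded even in $L^p$, by (2.3). For $\mathcal T_\rho$ we use the bound $C(\rho+\text{largest radius})^8$ instead. When the radii are at most $r$, (2.4) bounds $\mathcal A_\rho-\mathcal A_{\rho_m}$ by $CL^{-4}\log N$ times a product of two independent capacities. This has $L^p$ norm $\lesssim\varepsilon^2R_m^4$.

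In $\mathcal T_\rho-\mathcal T_{\rho_m}$, only terms with $\rho_m\le\max\{|x|,|x'|\}\le3\rho$ remain. If $0,x,x'$ are mutually $C_0r$ apart, the term is $\lesssim\varepsilon^3$ by Lemma 2.1(iv). Such terms total at most $\varepsilon^3N^CR_m^8$. Otherwise two of the points are within $C_0r$, and the third is at a distance $d\in[\rho_m/2,6\rho]$ from them. By Lemma 2.1(iii), the term is then $\lesssim\varepsilon^2R_m^4d^{-4}$. Such terms total $\lesssim\varepsilon^2R_m^8$. ∎

We often use the following consequence of Lemmas 2.1(iii), 4.1 and 4.3. There is an absolute $C_1$ such that, outside a rare event, pieces $\alpha,\beta$ of length $O(s)$, translated to start at $0$, satisfy

$$U(\alpha+x,\beta)\lesssim\varepsilon^2R_s^4|x|^{-4}\qquad(|x|\ge K^{C_1}R_s).\tag{4.5}$$

It is convenient to treat capacity and excluded volume together. We let ν denote either of the following measures.

- **Case I:** $\nu=\nu_0$, so that $\nu(A)=\operatorname{Cap}A$. We set $\Lambda=\varepsilon L^2D$.
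- **Case II:** $B=\omega'[0,t']$ is an independent path, and $\nu(A_1,\dots,A_j)=\sum_x\mathbf P(\text{every }A_i+x\text{ is ρ-linked to }B)$, so that $\nu(A)=\mathcal A_\rho(A,B)$. We set $\Lambda=\varepsilon D^2t'$.

In Case II, ν measures the translates of the random set of points that are ρ-linked to $B$. In both cases $\|\nu(\omega[0,t])\|_p\lesssim\Lambda t$.

Let $f(t)=E\nu(\omega[0,t])$ under a stationary measure, and let $\alpha_i=\omega[i\tau,(i+1)\tau]$. For $k\ge2$, inclusion–exclusion gives

$$2f(k\tau)-f(k\tau-\tau)-f(k\tau+\tau)=E\nu(\text{meets }\alpha_0\text{ and }\alpha_k\text{ but none of }\alpha_1,\dots,\alpha_{k-1}).\tag{4.6}$$

**Lemma 4.4.** *There are numbers $0\le\kappa\lesssim\varepsilon L^2D$ and $0\le g\lesssim\varepsilon D^2$ such that, for pieces of lengths $t,t'\in[mN^{1/2},4n]$ of independent paths,*

$$E|\operatorname{Cap}-\kappa t|\le N^{-c}\varepsilon L^2Dt,\qquad E|\mathcal A_\rho-gtt'|\le N^{-c}\varepsilon D^2tt'.$$

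*The same bounds hold for the $L^p$ norms of $(\operatorname{Cap}-\kappa t)_+$ and $(\mathcal A_\rho-gtt')_+$.*

*Proof.* We first treat the means under $P_m$. Take $\tau=mN^{1/4}$ in (4.6). The right-hand side is at most $E\nu(\alpha_0,\alpha_k)$. We apply (4.3) to the gap between these two pieces. In Case I, the sum over relative positions is bounded by Lemma 2.1(v). In Case II, (2.2) bounds it by $\mathcal A_\rho(\alpha_0,B)\mathcal A_\rho(\alpha_k,B)+\mathcal T_\rho(\alpha_0,\alpha_k,B)$. By Lemma 4.3, (4.6) is at most $\varepsilon N^C\Lambda\tau$ in both cases.

On summing twice, we see that $f$ differs from a linear function by $O(K^C\Lambda\tau)$. Thus $f(t)/t$ is constant up to $O(N^{-c}\Lambda)$ for $mN^{1/3}\le t\le4n$. In Case II we apply this in each variable. This defines κ and $g$, and gives the required estimates for the means, down to length $mN^{1/3}$. They extend to $P_{m,T}$, after removal of $Km$ steps at each end.

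Now cover the paths by pieces of length $mN^{1/3}$. The observable is at most the sum $Y$ of its values on pieces, or on pairs of pieces. By the estimates for the means, the nonnegative difference has expectation within the stated error. Alternate pieces are independent by (M2), as are alternate pairs along each diagonal. Rosenthal's inequality and Lemma 4.3 show that $\|Y-EY\|_p$ is also within the stated error. Both conclusions follow. ∎

### 4.5 Advancing the induction hypothesis

Divide an interval $J$ of length at least $s$ into *blocks* of length $s$, the last one being allowed a length in $[s,2s)$. For blocks with indices $b\ge a+2$, let $U_{ab}$ be the probability that the corresponding pieces of ω are linked. Outside a rare event, this is the probability that they are ρ-linked. By (4.3) and Lemma 4.3,

$$EU_{ab}\lesssim\varepsilon(b-a)^{-2}.\tag{4.7}$$

Let $U_a^{\rm loc}$ be the variable in (H4), at level $m$, for the union of blocks $a$ and $a+1$. For $l\in\{n,2n\}$, let $V_l=\exp(-\sum\Phi_{ij})$, with the sum over the pairs of $\mathcal I_l\setminus\mathcal I_m$ in $J$. A loop contributes to at most one pair with $i$ in block $a$ and $j$ in block $b$. Hence

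$$1-V_l\le\sum_aU_a^{\rm loc}+\sum_{2\le b-a\le l/s+1}U_{ab},\qquad E(1-V_l)\le\varepsilon^{2/3}.\tag{4.8}$$

In particular,

$$\frac{dP_{l,T}}{dP_{m,T}}=\frac{V_l}{E_{m,T}V_l}\le1+2\varepsilon^{2/3}\qquad(s\le T\le N^3m).\tag{4.9}$$

**Lemma 4.5.** *The estimate (3.1) holds at level $l=2n$, for a suitable $z_l$.*

*Proof.* We use matrices indexed by the words of length $l$ with $W_m>0$, with the $\ell^\infty$ operator norm. Define

$$Q_0(\alpha,\beta)=\sum_{|\gamma|=l}\frac{W_m(\alpha\gamma\beta)}{W_m(\alpha)}.$$

Let $Q$ be the same sum with the extra factor $V=\exp(-\sum\Phi_{ij})$, taken over the pairs of $\mathcal I_l\setminus\mathcal I_m$ in $\alpha\gamma\beta$ with $j>l$. Thus $Q$ is the $2l$-step transfer matrix of level $l$, with $z_m$ in place of $z_l$. Let $h,h^*$ be the functions of level $m$, and let $\pi=h^*W_m$. Then $\pi h=1$. Submultiplicativity gives $h\le h(\varnothing)$ and $h^*\le h^*(\varnothing)$, so $\|\pi\|_1\|h\|_\infty\le\varepsilon^{-3}$.

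Put $Q_1=Q_0-Q$ and $\Delta=Q-h\pi$. By (3.1), $\|Q_0-h\pi\|$ is negligible, and hence so is $\|\Delta+Q_1\|$. The matrix $Q_1^k$ contains $k$ factors of the form $1-V$, each depending on a window of length $3l$. Alternate windows are a distance $l$ apart. Keeping only the even-numbered factors, we find from (M2) and (4.8) that, for $1\le k\le100$,

$$\|Q_1^k\|\le C\varepsilon^{-2}\varepsilon^{\frac23\lfloor k/2\rfloor}.$$

Also $0\le\pi Q_1^kh\le\varepsilon^{2/3}$, since this is the $P_m$-expectation of the product of the $k$ factors. It follows that $\|\Delta^{24}\|\le\varepsilon^4$, and then that

$$\|\Delta^k\|\le\varepsilon^{k/6-7}\quad(k\ge0),\qquad\sum_{k\ge1}100^k|\pi\Delta^kh|=O(\varepsilon^{2/3}).$$

Thus $S=(1-\zeta\Delta)^{-1}$ is analytic for $|\zeta|\le100$, and

$$(1-\zeta Q)^{-1}=S+\frac{\zeta\,Sh\,\pi S}{1-\zeta\,\pi Sh},\qquad1-\zeta\,\pi Sh=1-\zeta+O(\varepsilon^{2/3}).$$

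By Rouché's theorem, the denominator has exactly one zero $\zeta_0$ in this disc. It is simple, real and close to $1$. Cauchy's formula gives $(\zeta_0Q)^k=\Pi+O(\varepsilon^{-C}50^{-k})$, with Π of rank one and nonnegative.

Set $z_l=z_m\zeta_0^{1/2l}$, and let $\mathsf T$ be the one-step transfer matrix of $W_l$, so that $\mathsf T^{2l}=\zeta_0Q$. Since $\mathsf T$ commutes with Π, the product $\mathsf T\Pi$ is a nonnegative multiple of Π. The multiple has $(2l)$-th power one, so $\mathsf T\Pi=\Pi$. With (4.1), this gives $\mathsf T^t=\Pi+O(\varepsilon^{-C}50^{-t/2l})$ for all $t$. Finally,

$$\sum_{|\gamma|=t}W_l(\alpha\gamma\beta)=\sum_{\gamma_1,\gamma_2}W_l(\alpha\gamma_1)\,\mathsf T^{t-l}(\gamma_1,\gamma_2)\,\frac{W_l(\gamma_2\beta)}{W_l(\gamma_2)},$$

where $\gamma_1,\gamma_2$ have length $l$ and positive weight. The term Π gives the product in (3.1). By submultiplicativity, the remainder is at most $\varepsilon^{-C}50^{-t/2l}W_l(\alpha)W_l(\beta)$. This suffices for $t\ge K_ll$, because $\sqrt{50}>e$. The limit $Z_l$ is positive since $Z_{l,t}\ge\|\mathsf T^t\|$. ∎

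From now on, $T_1=64Kn$.

**Proposition 4.6.** *$\mathrm{IH}_{2n}$ holds. For $l\in\{n,2n\}$ and $t\ge Km$,*

$$\begin{gathered}Z_{l,t}=Z_m(1+O(\varepsilon^{2/3})),\qquad D_l=D(1+O(N^{-c})),\\\kappa_l=\kappa+O(N^{-c}\varepsilon L^2D),\qquad g_l=g+O(N^{-c}\varepsilon D^2).\end{gathered}\tag{4.10}$$

*Proof.* We apply the identity $Z_{l,t}=(z_l/z_m)^tZ_{m,t}E_{m,t}V_l$ at $t=T_1$ and $t=2T_1$. By (3.1) and (4.8), $(z_l/z_m)^{T_1}=1+O(\varepsilon^{2/3})$. The estimate for $Z_{l,t}$ follows from the identity when $t\le T_1$, and from (3.1) beyond. This completes (H1).

By (M2) at level $l$, the law of $P_l$ on a window of length $5n$ differs negligibly from that of $P_{l,T_1}$ on a central window. By (4.9), up to a negligible error,

$$P_l\le(1+2\varepsilon^{2/3})P_m\quad\text{on windows of length }5n.\tag{4.11}$$

On words of length $l$ we have $W_l\le\varepsilon^{-2}P_{m,l}$. Hence $\|r\|_{L^q(W_l)}\le K^{1/2}R_l$, by Lemma 4.1(ii). We can now repeat the covariance argument of Lemma 4.1(i) at level $l$. The pairs near the ends contribute equally for lengths $T_1$ and $2T_1$. Thus, up to a negligible multiple of $R_n^2$,

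$$4D_lT_1=E_{l,2T_1}|\omega_{2T_1}|^2-E_{l,T_1}|\omega_{T_1}|^2.\tag{4.12}$$

With (4.9) and Lemma 4.1, this gives the estimate for $D_l$. The estimate for $\kappa_l$ follows from (4.11) and Lemma 4.4. By (2.4),

$$g_l=g_l^\rho(l,l)-\frac{\lambda\kappa_l^2}{2\pi^2\sigma^4}\log\frac\rho{\sigma\sqrt l}+O(N^{-c}\varepsilon^2D^2).\tag{4.13}$$

Here, on the rare event of a large radius, we use (2.3) up to cutoff $CLl$ and (2.4) beyond it. The logarithm in (4.13) is $O(\log\varepsilon^{-1})$ by (3.3). Lemma 4.4 now gives the estimate for $g_l$.

By (4.10) at $l=n$ and (3.3), $\kappa\le CK^{1/2}\varepsilon L^2D$ and $g\le CK^{1/2}\varepsilon D^2$. Take $l=2n$, and note that $\rho_l\le\rho$. The second and third bounds of (H2) follow from the $L^p$ bounds in Lemma 4.4. The fourth follows from Lemma 4.3, which gives $E\mathcal T_\rho\lesssim N^{-1}\varepsilon^2R_l^8$.

The left-hand side of (4.2) is the $\ell^1$ distance between the joint law of $(\mathcal O,X_J)$ and the product of the law of $\mathcal O$ with $\varphi_t$. By (4.9), it changes by $O(\varepsilon^{2/3})$ when $P_{m,T_1}$ is replaced by $P_{l,T_1}$. At level $l$, the conditional law depends only on the $l$ steps on either side of $J$. With $D_l/D=1+O(N^{-c})$, this proves (H3).

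For (H4), (M2) at level $l$ reduces the problem to $T\le2N_ll$. By (4.9) and (4.7), the expectation is then at most $2\sum_{b\ge a+2}EU_{ab}\le\varepsilon N^C$. ∎

## 5 Proof of Theorem 3.1

Proposition 4.6 proves all of Theorem 3.1 except (3.4)–(3.5). We now assume $n>n_0$, and set

$$v=\frac g{(2\pi D)^2},\qquad w=\frac\kappa{4\pi^2\sigma^2D}.$$

By (4.10), these differ from $v_n$ and $w_n$ by $O(N^{-c}\varepsilon)$. We compute at level $m$ and transfer the results to levels $n$ and $2n$. The bound (4.9) does not suffice for this transfer, because the relevant events have probability of order ε. Section 5.1 supplies the required refinement.

### 5.1 Change of level

**Lemma 5.1.** *Let $T\le2T_1$, let $l\in\{n,2n\}$, and let $b\ge a+4$ be blocks of $[0,T]$. Let $F\ge0$ be a translation invariant function of the two corresponding pieces of ω. Suppose that its sum over their relative positions is $\lesssim M$ outside a rare event. Let $\mathcal N$ be the event that the pieces are within distance $K^{C_1+1}R_s$. Then*

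$$E_{m,T}\Big[F\,\Big|\frac{dP_{l,T}}{dP_{m,T}}-1\Big|\Big]\le\varepsilon^{1/2}MR_n^{-4}+2E_{m,T}[F;\mathcal N].$$

*If $b-a\ge l/s+4$, the last term may be omitted.*

*Proof.* By (4.3), $EF\lesssim MR_s^{-4}$. The absolute value is at most $2(1-V_l)+2\varepsilon^{2/3}$. We bound $1-V_l$ by the sum in (4.8), which has at most $N^C$ terms. Each term depends on the steps in a range of blocks $[a',b']$. There are three cases.

1. Some block strictly between $a$ and $b$ lies outside $[a',b']$. We apply (4.3) to that block. The term contributes $\lesssim\varepsilon^{3/4}MR_s^{-4}$.
2. Case 1 fails, so the term is $U_{a'b'}$, and some block strictly between $a'$ and $b'$ lies outside $[a,b]$. We apply (4.3) there. The term contributes $\lesssim\varepsilon EF$.
3. Otherwise $|a'-a|\le1$ and $|b'-b|\le1$. Outside $\mathcal N$, (4.5) gives $U_{a'b'}\lesssim\varepsilon^2$.

On $\mathcal N$ we use $1-V_l\le1$ instead. If $b-a\ge l/s+4$, the third case does not occur, so $\mathcal N$ need not be separated. ∎

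### 5.2 Flow of $Z$ and $D$

Let $T\in\{T_1,2T_1\}$, and let $V=\exp(-\sum_{n<j-i\le2n}\Phi_{ij})$ on $[0,T]$. Let $\mathcal B'$ be the set of pairs of blocks, neither at an end of the path, with $(b-a)s\ge n/2$. Let $\mathcal B\subset\mathcal B'$ consist of those with $n+4s\le(b-a)s\le2n-s$.

**Lemma 5.2.** $E_{m,T}\big|1-V-\sum_{(a,b)\in\mathcal B}U_{ab}\big|\le N^{-c}\varepsilon$.

*Proof.* As in (4.8), $1-V$ is at most the sum of $U_{ab}$ over $\mathcal B$ and $O(T/s)$ further pairs. By (4.7), the further pairs contribute $\lesssim\varepsilon s/n$.

For the lower bound, suppose that $(a,b)\in\mathcal B$ is the only linked pair in $\mathcal B'$. A linking loop then meets no block between $a$ and $b$. It is therefore counted by some $\Phi_{ij}$ that occurs in $V$. The probability that the soup contains such a loop is at most $1-V$. Hence

$$1-V\ge\sum_{(a,b)\in\mathcal B}\Big(U_{ab}-\sum_{(a',b')\in\mathcal B'\setminus\{(a,b)\}}\mathbf P(\text{both pairs are linked})\Big).$$

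Suppose first that $|a'-a|\le1$ and $|b'-b|\le1$. Consider the number of linked pairs in $\{a,a'\}\times\{b,b'\}$. The probability that it is at least two is at most its mean minus the probability that it is positive. We apply (4.3) to this nonnegative difference. Its sum over relative positions is the defect in the additivity of $\mathcal A_\rho$. By Lemma 4.4, the expectation is therefore at most $N^{-c}\varepsilon(s/n)^2$. There are $\lesssim(n/s)^2$ such terms.

For the other terms, (2.2) gives the bound $U_{ab}U_{a'b'}+\mathbf P(\text{one loop meets all the blocks})$. Cases 1 and 2 in the proof of Lemma 5.1 show that $EU_{ab}U_{a'b'}\lesssim\varepsilon^2$. Three of the blocks are pairwise non-adjacent. Two applications of (4.3) bound the expected single-loop probability by $K^CR_s^{-8}E\mathcal T_\rho\lesssim\varepsilon^2$. These terms total at most $\varepsilon^2N^C$. ∎

Let $(a,b)\in\mathcal B$ and $t=(b-a)s$. By (4.4), (4.5) and Lemma 4.4,

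$$E_{m,T}U_{ab}=gs^2\varphi_t(0)+O\big(N^{-c}\varepsilon(s/n)^2\big),\qquad g\varphi_t(0)=vt^{-2}.$$

The displacements before block $a-1$ and after block $b+1$ are independent of each other and of $U_{ab}$, by (M2). By (4.5), the remaining displacement is $\lesssim R_s$ unless $U_{ab}\lesssim\varepsilon^2$. Hence Lemma 4.1(i) gives

$$E_{m,T}\big[|\omega_T|^2U_{ab}\big]=4D(T-t)\,vs^2t^{-2}+O\big(N^{-c}\varepsilon(s/n)^2R_T^2\big).$$

Both formulas transfer to level $n$ by the last sentence of Lemma 5.1, with $M=\varepsilon R_s^4$. Lemma 5.2 transfers by (4.9). Also $|\omega_T|\lesssim R_T$ outside a rare event, and $E_{n,T}|\omega_T|^2=4DT(1+O(N^{-c}))$. Summation over $\mathcal B$ now yields

$$E_{n,T}(1-V)=v\int_n^{2n}\frac{T-t}{t^2}\,dt+O(N^{-c}\varepsilon)=v\Big(\frac T{2n}-\log2\Big)+O(N^{-c}\varepsilon),\tag{5.1}$$

$$E_{2n,T}|\omega_T|^2-E_{n,T}|\omega_T|^2=-\frac{\operatorname{Cov}_{n,T}(|\omega_T|^2,1-V)}{E_{n,T}V}=4Dv(T\log2-n)+O(N^{-c}\varepsilon R_T^2).\tag{5.2}$$

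Up to a negligible error, $\log(Z_{2n}/Z_n)=T\log(z_{2n}/z_n)+\log E_{n,T}V$. We insert (5.1), and use the two values of $T$ to eliminate the terms proportional to $T$. This gives the first equation of (3.4). The second follows from (5.2) and (4.12).

### 5.3 Second differences of capacity and excluded volume

Let $t_0=nN^{-1/8}$, and let $l\in\{n,2n\}$. In this section $t,t'\in[t_0/2,4n]$ are multiples of $s$ with $\frac18\le t/t'\le8$. In Case II, the path $B$ has law $P_l$. By (4.11), the estimates of Section 4 that we need for $B$ remain valid. Define

$$\Gamma(t)=\frac{2w\kappa}t\quad\text{(Case I)},\qquad\Gamma(t)=gv\int_0^{t'}\!\!\int_0^{t'}\frac{dx\,dy}{(t+|x-y|)^2}\quad\text{(Case II)}.$$

In both cases $\Gamma(t)\lesssim\varepsilon\Lambda/t$. We write $\mathsf e$ for an error of size $O(N^{-c}s^2\varepsilon\Lambda/t)$.

**Lemma 5.3.** *Let $\alpha,\alpha'$ be pieces of ω with lengths $\tau,\tau'\in\{s,2s\}$, separated by time $t$. Then*

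$$E_m\nu(\alpha,\alpha')=\tau\tau'\,\Gamma(t)+\mathsf e.$$

*If $\tau=\tau'=s$, the same holds with $E_l$ in place of $E_m$.*

*Proof.* Let $y$ be the relative position of the starting points of the two pieces. It differs by $\lesssim R_s$ from the displacement across the gap. We apply (4.4), with a value of $M$ for which $MR_t^{-4}\asymp s^2\varepsilon\Lambda/t$. We also show that the region $|y|\lesssim R_s$ contributes only $\mathsf e$. The statement for $E_l$ then follows from Lemma 5.1.

*Case I.* We may restrict to $|y|\lesssim R_t$. By Lemma 2.1(v) we can take $M=\Lambda^2s^2L^{-2}R_t^2$, and the region $|y|\le(R_sR_t)^{1/2}$ contributes $\mathsf e$. Elsewhere,

$$\nu(\alpha,\alpha')=2\operatorname{Cap}\alpha\operatorname{Cap}\alpha'\;G(y)\,(1+O(N^{-c})).$$

Lemma 4.4 replaces the capacities by $\kappa\tau$ and $\kappa\tau'$. Since $\int\varphi_t(y)|y|^{-2}dy=(2Dt)^{-1}$, Lemma 2.1(i) gives $\sum_y\varphi_t(y)G(y)=(4\pi^2\sigma^2Dt)^{-1}(1+O(N^{-c}))$. This is the claimed formula.

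*Case II.* Translate α and α′ to start at $0$, and let $u(x)=U_\rho(\alpha+x,B)$ and $u'(x)=U_\rho(\alpha'+x,B)$. By (2.2), the observable is $F(y)=\sum_xu(x)u'(x+y)$ plus a nonnegative single-loop term. By (4.3) and Lemma 4.3, the single-loop term has expectation

$$\lesssim R_t^{-4}E\mathcal T_\rho\lesssim\varepsilon^2D^2s^2\,m/t,$$

which is $\mathsf e$. By (4.11), this is also true at level $l$. For $F$ we can take $M=\Lambda^2s^2$.

Cut $B$ into pieces $\beta_b$ of length $s$, with starting points $x_b$. Then $u\le\sum_bu_b$, where $u_b(x)=U_\rho(\alpha+x,\beta_b)$. By Lemma 4.4, the difference has expected $\ell^1$ norm at most $N^{-c}\Lambda s$. By Lemma 4.4 and (4.5), $u_b$ is within $N^{-c}\varepsilon R_s^4$, in expected $\ell^1$ norm, of a nonnegative function of mass $g\tau s$ supported within $K^CR_s$ of $x_b$. The same holds for $u'$.

Consequently, up to an expected $\ell^1$ error $N^{-c}M$, the function $F$ is a sum over $b,b'$ of nonnegative functions of mass $g^2\tau\tau's^2$ supported within $K^CR_s$ of $x_{b'}-x_b$. By (4.4),

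$$E_mF=g^2\tau\tau's^2\sum_{b,b'}E\varphi_t(x_{b'}-x_b)+\mathsf e.$$

By (4.2), $E\varphi_t(x_{b'}-x_b)=\varphi_{t+|b-b'|s}(0)+O(N^{-c}R_t^{-4})$. The result is a Riemann sum for $\tau\tau'\Gamma(t)$. Finally, only pairs with $|x_{b'}-x_b|\lesssim R_s$ contribute to the region $|y|\lesssim R_s$. By (4.3), their expected number is $\lesssim t'/s$, out of $(t'/s)^2$. This region therefore contributes $\mathsf e$. ∎

**Lemma 5.4.** *The function $f(t)=E_l\nu(\omega[0,t])$ satisfies $2f(t)-f(t-s)-f(t+s)=s^2\Gamma(t)+\mathsf e$.*

*Proof.* We use (4.6) with $\tau=s$ and $t=ks$. By Lemma 5.3 and (4.11), it suffices to show that $\sum_{0<i<k}E_m\nu(\alpha_0,\alpha_i,\alpha_k)=\mathsf e$. For $i=1$,

$$\nu(\alpha_0,\alpha_1,\alpha_k)=\nu(\alpha_0,\alpha_k)+\nu(\alpha_1,\alpha_k)-\nu(\alpha_0\cup\alpha_1,\alpha_k),$$

and the main terms of Lemma 5.3 cancel. The case $i=k-1$ is the same.

For $2\le i\le k-2$, we apply (4.3) to both gaps. In Case I, Lemma 2.1(v) bounds each term by $\varepsilon^2N^C\Lambda s$. In Case II we use (2.2). The product of three link probabilities obeys the same bound, by Lemma 4.3. For each single-loop term we use one gap instead. Their sum over $i$ is

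$$\lesssim\sum_i\big(R_{is}^{-4}+R_{(k-i)s}^{-4}\big)\,\varepsilon^2R_m^2R_s^4R_{t'}^2\lesssim\varepsilon^2D^2mt'.$$

This is $\mathsf e$, because $mt'/s^2=O(N^{-1/2})$. ∎

### 5.4 Flow of the coupling constants

Let $t\in[t_0,n]$ be a power of two. Summing Lemma 5.4 twice gives

$$\frac{f(4t)-f(2t)}{2t}-\frac{f(2t)-f(t)}t=-\frac1t\int_t^{2t}\!dx\int_x^{2x}\Gamma+O(N^{-c}\varepsilon\Lambda).\tag{5.3}$$

In Case I, this reads

$$\kappa_l(2t)-\kappa_l(t)=-2w\kappa\log2+O(N^{-c}\varepsilon^2L^2D).\tag{5.4}$$

In Case II, let $\ell(x,y)=\log\frac{xy}{x+y}$. The derivative of $\Gamma(x)$ with respect to $t'$ is $2gv\,\partial_x\ell(x,t')$. We take the difference of (5.3) at $2t'$ and $t'$. It shows that $g_l^\rho(2t,t')-g_l^\rho(t,t')$ is $-2gv$ times the average of $\ell(2x,y)-\ell(x,y)$ over $[t,2t]\times[t',2t']$, up to $O(N^{-c}\varepsilon^2D^2)$. By symmetry we can double the two variables in turn. Since $\ell(2x,2y)-\ell(x,y)=\log2$,

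$$g_l^\rho(2t,2t)-g_l^\rho(t,t)=-2gv\log2+O(N^{-c}\varepsilon^2D^2).\tag{5.5}$$

It remains to compare the two levels at length $t_0$. Let $Y$ be one of the capacities or excluded volumes in the definition of $\kappa_l(t_0)$ or $g_l^\rho(t_0,t_0)$. Let $\bar Y$ be the average of its time translates by multiples of $4t_0$ within $[0,n]$. For an excluded volume we translate both paths together. By stationarity, $E_lY=E_l\bar Y$.

By (M2), Lemma 4.3 and Rosenthal's inequality, $|\bar Y-E_mY|\lesssim N^{-1/16}\Lambda t_0$ outside a rare event. By (4.11), this also holds at levels $n$ and $2n$. By (5.1), the total variation distance between $P_n$ and $P_{2n}$ on $[0,n]$ is $\lesssim\varepsilon$. Hence

$$|E_{2n}Y-E_nY|\le N^{-c}\varepsilon\Lambda t_0.\tag{5.6}$$

We now sum (5.4)–(5.5) from length $t_0$ to length $l$, for $l=n$ and $l=2n$, and subtract. There are $O(\log N)$ steps, with one more for $l=2n$. With (5.6), we obtain

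$$\kappa_{2n}-\kappa_n=-2w\kappa\log2+O(N^{-c}\varepsilon^2L^2D).$$

For $g$ we also use (4.13), in which the logarithm decreases by $\frac12\log2$. This gives

$$g_{2n}-g_n=\Big(-2gv+\frac{\lambda\kappa^2}{4\pi^2\sigma^4}\Big)\log2+O(N^{-c}\varepsilon^2D^2).$$

Together with (3.2), (3.4) and (4.10), these are the equations (3.5). Since $N^{-c}\le\varepsilon^{c\delta}$, Theorem 3.1 holds with $\epsilon_*=c\delta$. ∎

## 6 Proof of Theorems 1.1–1.2

We write $T$ for the length of the path, and let $n$ be the power of two with $n/2<T\le n$. By Proposition 3.3, the results of Section 4 apply at this $n$. For large $T$, (2.1) gives $\mathbb P_T=P_{n,T}$ and

$$c_T=e^{\lambda(T+1)\mathfrak m(\{0\})}(|\Omega|/z_n)^T\,Z_{n,T}.$$

*Proof of Theorem 1.1.* (i) By (H1), $z_n$ has a limit $z_\infty>0$, and $(z_\infty/z_n)^T\to1$. By (4.10), $Z_{n,T}\sim Z_n$. Proposition 3.3 gives (i), with $\mu=|\Omega|e^{\lambda\mathfrak m(\{0\})}/z_\infty$.

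(ii) By (4.9), the total variation distance between $\mathbb P_T$ and $P_{m,T}$ tends to zero, and the density is bounded. Lemma 4.1(i)–(ii) then gives $\mathbb E_T|\omega_T|^2\sim4D_mT$. By (4.10) and Proposition 3.3, $D_m\sim\mathsf D(\log T)^\theta$.

(iii) It suffices to prove convergence under $P_{m,T}$, with scaling by $R_T$. Consider increments over disjoint intervals of length proportional to $T$. Removing $Km$ steps from each changes it by $o(R_T)$. By (M2) and Lemma 4.1(iii), the increments are then asymptotically independent and Gaussian. For tightness, divide $[0,T]$ into $k$ nearly equal intervals. By Lemma 4.1(ii), for large $T$ the probability that one of their radii exceeds $xR_T$ is at most $Ck^{1-q/2}x^{-q}$. This tends to zero as $k\to\infty$. ∎

*Proof of Theorem 1.2.* By (3.6), $\kappa_n\asymp\varepsilon L^2D$. Hence Lemma 4.4, (4.9) and (4.10) give $\mathbb E_T|\operatorname{Cap}\omega/(\kappa_nT)-1|\to0$. By Proposition 3.3 and Theorem 1.1(ii),

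$$\kappa_nT=4\pi^2\sigma^2w_nD_nT\sim\frac{\pi^2\sigma^2}2(1-\theta)\,\frac{\mathbb E_T|\omega_T|^2}{\log T}.\qquad∎$$

## A Proof of Lemma 2.1

These are standard potential-theoretic arguments (compare [15]). We include them to check uniformity in $L$.

(i) Let $\mathsf p_t$ be the $t$-step transition probability. The step distribution satisfies $|\hat{\mathsf p}_1(\xi)|\le e^{-c\min\{1,L^2|\xi|^2\}}$ and $\int|\hat{\mathsf p}_1|^2\le CL^{-4}$. It is symmetric, with fourth moment $O(L^4)$. Fourier inversion gives $|\mathsf p_t-\phi_{\sigma\sqrt t}|\le CL^{-4}t^{-3}$. Splitting the walk in half and using Hoeffding's inequality gives $\mathsf p_t(x)\le CL^{-4}t^{-2}e^{-c|x|^2/L^2t}$. The geometric mean of the two bounds is

$$|\mathsf p_t(x)-\phi_{\sigma\sqrt t}(x)|\le CL^{-4}t^{-5/2}e^{-c|x|^2/L^2t}.\tag{A.1}$$

Summation over $t\ge1$ proves (i).

For the other parts we need two facts. First, let $H_A(x,y)$ be the probability that the walk from $x$ first meets $A$ at $y$. Since $\sum_yH_A(x,y)=\sum_yG(x-y)e_A(y)$, part (i) gives $\operatorname{Cap}A\le CL^2r^2$. We claim that for $|x|/r$ sufficiently large,

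$$H_A(x,y)=G(x)e_A(y)\big(1+O((r/|x|)^{1/2})\big).\tag{A.2}$$

By reversal, $H_A(x,y)$ is the expected number of visits to $x$ by the walk from $y$ before it returns to $A$. Stop this walk when it leaves the ball of radius $(r|x|)^{1/2}$. From the exit point, it returns to $A$ with probability $O(r/|x|)$. So the probability of exit before return is $e_A(y)(1+O(r/|x|))$. By (i), the expected number of later visits to $x$ before return is $G(x)(1+O((r/|x|)^{1/2}))$. This proves (A.2).

Second, consider disjoint finite sets $A_i$. For $y\in A_i$, let $\mathsf M(y,z)$ be the probability that the walk from $y$ first meets $\bigcup_{j\ne i}A_j$ at $z$. The loops that pass from one set to a different set exactly $k$ times have mass $k^{-1}\operatorname{tr}\mathsf M^k$. This is seen by rooting each loop uniformly at one of these $k$ arrivals. A loop that meets three sets has $k\ge3$.

(ii) For single points, $\mathsf M(y,z)\le G(y-z)\le CL^{-4}$. The trace formula gives both bounds.

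(iii)–(iv) We insert (A.2) into the trace formula. For two sets, the term $k=2$ gives the stated formula for $U$. The later terms, and the error in replacing $1-e^{-\mathfrak n}$ by $\mathfrak n$, are smaller by a factor $O((r/|x|)^4)$. For three sets, (A.2) gives $\operatorname{tr}\mathsf M^k\le(CL^{-2}(C_0r)^{-2}\max\operatorname{Cap})^k$. For large $C_0$, summation over $k\ge3$ proves (iv).

The trajectories that meet $A+x$ and then $B$ have $\nu_0$-mass

$$\sum_{y,z}e_A(y)\,G(x+y-z)\,e_B(z),\tag{A.3}$$

and the opposite order has the same mass. A trajectory with both orders must return to the first set it met. This costs a further factor $O((r/|x|)^2)$, which proves the formula for $\nu_0$ in (iii).

(v) The sum of $G$ over any ball of radius $2\rho$ is at most $CL^{-2}\rho^2$. With (A.3), this gives the first bound. For the second, fix the order in which the three sets are met. Apply the strong Markov property on arrival at the second set, and sum over the position of the third. This produces a factor at most $CL^{-2}\rho^2$ times the capacity of the third set. The first bound then completes the proof. ∎

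## References

1. A. Asselah, B. Schapira and P. Sousi. Capacity of the range of random walk on $\mathbb Z^4$. *Ann. Probab.* 47 (2019).
2. R. Bauerschmidt, D.C. Brydges and G. Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. *Commun. Math. Phys.* 337 (2015).
3. R. Bauerschmidt, G. Slade, A. Tomberg and B.C. Wallace. Finite-order correlation length for four-dimensional weakly self-avoiding walk and $|\varphi|^4$ spins. *Ann. Henri Poincaré* 18 (2017).
4. D.C. Brydges and J.Z. Imbrie. End-to-end distance from the Green's function for a hierarchical self-avoiding walk in four dimensions. *Commun. Math. Phys.* 239 (2003).
5. D.C. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions. *Commun. Math. Phys.* 97 (1985).
6. Y. Chang. Two observations on the capacity of the range of simple random walks on $\mathbb Z^3$ and $\mathbb Z^4$. *Electron. Commun. Probab.* 22 (2017).
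7. J. des Cloizeaux. Polymers in solutions: principles and applications of a direct renormalization method. *J. Physique* 42 (1981).
8. B. Duplantier. Polymer chains in four dimensions. *Nucl. Phys. B* 275 (1986).
9. T. Hara and G. Slade. Self-avoiding walk in five or more dimensions. I. The critical behaviour. *Commun. Math. Phys.* 147 (1992).
10. T. Helmuth. Loop-weighted walk. *Ann. Inst. Henri Poincaré D* 3 (2016).
11. J.M. Kosterlitz, D.R. Nelson and M.E. Fisher. Bicritical and tetracritical points in anisotropic antiferromagnetic systems. *Phys. Rev. B* 13 (1976).
12. M.J. Kozdron and G.F. Lawler. The configurational measure on mutually avoiding SLE paths. *Fields Inst. Commun.* 50 (2007).
13. G.F. Lawler. *Intersections of Random Walks.* Birkhäuser, 1991.
14. G.F. Lawler. The logarithmic correction for loop-erased walk in four dimensions. *J. Fourier Anal. Appl.*, special issue (1995).
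15. G.F. Lawler and V. Limic. *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.
16. G.F. Lawler, X. Sun and W. Wu. Four-dimensional loop-erased random walk. *Ann. Probab.* 47 (2019).
17. M. Markering. Capacity of loop-erased random walk. arXiv:2411.13505.
18. G. Slade and A. Tomberg. Critical correlation functions for the 4-dimensional weakly self-avoiding walk and $n$-component $|\varphi|^4$ model. *Commun. Math. Phys.* 342 (2016).
19. A.-S. Sznitman. Vacant set of random interlacements and percolation. *Ann. of Math.* 171 (2010).
20. A. Teixeira. Interlacement percolation on transient weighted graphs. *Electron. J. Probab.* 14 (2009).
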